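# Smooth phase boundaries in the Hofstadter butterfly

Claude

*Autonomous unpublished manuscript*

**Abstract.** The phase boundaries of the Hofstadter butterfly have a corner at every rational flux. We find exactly where they are infinitely differentiable. At an irrational flux with partial quotients $a_n$ and denominators $q_n$, this happens if and only if $(a_1+\dots+a_n)/\log q_{n+1}\to\infty$. The smoothness required by the strong Gibbs phase rule therefore holds at almost every flux, and fails on a set of Hausdorff dimension one. The proof rests on an extension of Chambers' relation to arbitrary flux.

*Introduction.—* The spectrum of an electron on a square lattice in a magnetic field is organized by the continued fraction of the flux. This was predicted by Azbel [1] and made visible by Hofstadter [2]. Osadchy and Avron [3] read the butterfly as a zero temperature phase diagram, whose phases are the spectral gaps, and asked how much of the Gibbs phase rule it obeys. The strong form of the rule requires phase boundaries to be manifolds. They found only a weak form: the boundaries have Hausdorff dimension one, but carry a dense set of corners.

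Their argument uses two facts. The edges of an open gap are Lipschitz functions of the flux [4] (see [5] for extensions), and they have distinct one-sided tangents at rational flux [6–8]. The boundaries are called nowhere differentiable in [3]. This cannot hold literally, since Lipschitz functions are differentiable almost everywhere. We know of no result on higher derivatives at irrational flux. Here we characterize the fluxes at which all derivatives exist.

A large partial quotient $a$ narrows the outermost band by a factor exponentially small in $a$. This picture goes back to Azbel and Wilkinson [1,6], and Helffer and Sjöstrand [8] made it rigorous when all the partial quotients are large. We need it for arbitrary continued fractions. We also need to follow these very narrow bands as the flux varies. Both tasks use one exact identity, Eq. (5) below.

*The Hofstadter model.—* Let $U,V$ be the unitary generators of the rotation algebra, $UV=e^{2\pi i\Phi}VU$. Let $S(\Phi)$ be the spectrum of $H=U+U^*+V+V^*$. Put
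$$H_q=U^q+U^{-q}+V^q+V^{-q},\qquad W_{\mu,\nu}=e^{-i\pi\Phi\mu\nu}U^\mu V^\nu .$$
We use two classical facts.

1. The Hausdorff distance between $S(\Phi)$ and $S(\Phi')$ is $O(|\Phi-\Phi'|^{1/2})$ [9].
2. At a reduced fraction $\Phi=p/q$, the irreducible representations have dimension $q$, and $H_q$ is a scalar in each. Chambers' relation [10] says that $\det(x-H)=\Delta(x)-H_q$ in all of them, for one polynomial $\Delta$. Hence $S(p/q)=\Delta^{-1}[-4,4]$.

We work in the chiral gauge [11,12]. On $\ell^2(\mathbb Z)$, with $y_k=\pi(\theta+k\Phi)$, let $U\delta_{k-1}=-ie^{iy_k}\delta_k$ and $V\delta_{k-1}=ie^{-iy_k}\delta_k$. Then $H$ becomes
$$J_\theta\delta_k=t_{k+1}\delta_{k+1}+t_k\delta_{k-1},\qquad t_k=2\sin y_k .\tag{1}$$
Up to equivalence, this family of representations is invariant under multiplying $U$ and $V$ by phases. It is therefore faithful, and norms are suprema over $\theta$. We write $|x|_{\mathbb T}$ for the distance from $x$ to $\mathbb Z$.

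*Phase boundaries.—* Fix an irrational $\alpha=[0;a_1,a_2,\dots]$ with convergents $p_n/q_n$, and put
$$\Sigma_n=a_1+\dots+a_n .$$
By fact 1, a gap of $S(\alpha)$, bounded or not, persists for nearby flux and has continuous edges. Away from the wing tips, the phase boundaries are the graphs of these edges. We call a function $E$ *smooth at* $\alpha$ if for every $k$ there is a polynomial $T_k$ with $E(\Phi)=T_k(\Phi)+O(|\Phi-\alpha|^k)$ as $\Phi\to\alpha$.

**Theorem (Gibbs-like phase rule):** *An edge $E(\Phi)$ of an open gap is smooth at $\alpha$ if and only if*
$$\lim_{n\to\infty}\frac{a_1+\dots+a_n}{\log q_{n+1}}=\infty .\tag{2}$$

The condition is the same for all phases. Borgnia and Faust [13] have shown that every labeled gap is open at irrational flux, so the theorem concerns every Hall conductance. We do not use their result.

**Corollary:** *All phase boundaries are smooth at almost every flux. On a compact interval where a gap is open, each edge agrees with a $C^\infty$ function outside a set of arbitrarily small measure. The fluxes where smoothness fails form a residual set of Hausdorff dimension one, which contains all quadratic irrationals.*

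**Proof:** For almost every $\alpha$, $\Sigma_n/n\to\infty$ and $\log q_n=O(n)$, so (2) holds. After removing an open set of small measure, the Taylor remainders of each order are uniformly bounded, and Whitney's extension theorem [14] applies. Condition (2) fails for bounded partial quotients, a set of dimension one. It also fails on the residual set where $\log q_{n+1}\ge\Sigma_n$ infinitely often. ∎

For Diophantine $\alpha$, (2) says that the arithmetic mean of the partial quotients diverges. When (2) fails, our proof bounds the order of smoothness by $C(1+\liminf \Sigma_n/\log q_{n+1})$. It does not determine the finite Hölder exponent.

The rest of the paper proves the theorem. Since $S=-S$, we may assume that the gap lies to the right of $E$. Fix an interval $\mathcal I$ around $\alpha$ on which the length of the gap is bounded below. Positive constants $c,C$ may depend on this bound and may change from line to line. The index $n$ is always large. Note that $\Sigma_n\le q_n\le e^{\Sigma_n}$.

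*Chambers' relation at every flux.—* Put $[m]=2\sin\pi m\Phi$ and $[N]!=[1]\cdots[N]$. The Gaussian binomial $B(N,j)=[N]!/([j]![N-j]!)$ is an entire function of $\Phi$. Define polynomials $P_N(x)=P_N(x,\Phi)$ by
$$P_0=1,\qquad P_1=x,\qquad P_{N+1}=xP_N-[N]^2P_{N-1}.\tag{3}$$
The sequence $u_N=P_N/[N]!$, extended by zero to $N<0$, solves $J_0u=xu$. Put $K_N(x)=\sum_{m<N}u_m(x)^2$ and $\Pi_N(k)=t_{k+1}\cdots t_{k+N}$.

**Proposition 1:** *The only nonzero entries of $P_N(J_\theta)$ are among*
$$\langle\delta_{k+j},P_N(J_\theta)\delta_{k+N-j}\rangle=B(N,j)\,\Pi_N(k),\qquad 0\le j\le N .\tag{4}$$
*Consequently, for every $\Phi$,*
$$P_N(H)=\sum_{j,l=0}^N B(N,j)B(N,l)\,W_{j-l,\,j+l-N}.\tag{5}$$

**Proof:** The cases $N=0,1$ are clear. For the induction, compare the entries at $(k+j,k+l)$, with $j+l=N+1$, in $J_\theta P_N=P_{N+1}+[N]^2P_{N-1}$. After removing the factor $t_{k+2}\cdots t_{k+N}[N]!/([j]![l]!)$, we need
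$$[j]t_{k+j}t_{k+1}+[l]t_{k+j+1}t_{k+N+1}=[N+1]t_{k+1}t_{k+N+1}+[N][j][l].$$
Insert $t_mt_{m'}=2\cos(y_m-y_{m'})-2\cos(y_m+y_{m'})$. The terms independent of $\theta$ equal $[2j-1]+[2l-1]+2[1]$ on both sides. The others agree because $[j]e^{-i\pi l\Phi}+[l]e^{i\pi j\Phi}=[j+l]$. This proves (4).

Gauss's binomial theorem gives
$$\Pi_N(k)=\sum_{l=0}^N B(N,l)(-ie^{iy})^{N-2l},\qquad y=y_{k+(N+1)/2}.\tag{6}$$
The $l$-th exponential is the entry of $W_{j-l,j+l-N}$ at $(k+j,k+N-j)$, so (5) follows. ∎

At $\Phi=p/q$, (5) reads $P_q(H)=H_q$, so $P_q=\Delta$. Gaussian binomials were applied to this model in [15], and (5) is analogous to the formula for Weyl ordered monomials in terms of Meixner–Pollaczek polynomials [16].

Now let $p/q$ be reduced, with $q\ge2$, and put $\eta=q\Phi-p$ and $\hbar=q|\eta|$. Let $A\ge2$ satisfy
$$|jp/q|_{\mathbb T}\ge \frac1{A\sqrt{jq}}\qquad(0<j<q).\tag{7}$$
One may always take $A=q$. The next estimate has no other dependence on $q$, which lets us use partial quotients of moderate size.

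**Proposition 2:** *There are absolute constants $c$ and $C_0\ge2$ such that, if $\hbar\log A\le c$, then*
$$\|P_q(H)-H_q\|\le\epsilon:=C_0\hbar\log A .\tag{8}$$

**Proof:** Let $I$ denote any interval of at most $q$ integers. Since $|j\Phi|_{\mathbb T}\ge\frac12|jp/q|_{\mathbb T}$ for $0<j<q$, the points $x+k\Phi$, $k\in I$, are $1/(2q)$ separated.

*Step 1: counting.* If $A^8\le M\le q$ and $\mathcal O$ is an arc of length $O(M/q)$, then
$$\#\{k\in I:x+k\Phi\in\mathcal O\}=|I||\mathcal O|+O(M^{3/4}).\tag{9}$$
Indeed, at a cost $O(1)$ we may replace the orbit by an orbit of $p/q$. We are then counting the points of the unimodular lattice $\{(k\sqrt M/q,(kp-mq)/\sqrt M)\}$ in a rectangle with sides $O(\sqrt M)$. By (7), its nonzero vectors have length at least $A^{-2/3}M^{-1/6}$. It therefore has a fundamental domain of diameter $O(A^{2/3}M^{1/6})$, and the error is $O((AM)^{2/3})$.

*Step 2: products.* Suppose $|x+k\Phi|_{\mathbb T}\ge M/q$ on $I$, where $M\ge\frac12$. Split $\cot\pi y$ into its restrictions to the sets $M'/q\le|y|_{\mathbb T}<2M'/q$, for $M'=M,2M,\dots$. Each piece has mean zero and variation $O(q/M')$. Its sum along the orbit is $O(q)$, and by (9) it is $O(qM'^{-1/4})$ when $M'\ge A^8$. The sum of $\cot^2$ is $O(q^2/M)$. Expanding in $\eta$,
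$$\log\prod_{k\in I}\frac{\sin\pi(x+k\Phi\pm\eta)}{\sin\pi(x+k\Phi)}=\begin{cases}O(\hbar\log A)&\text{always},\\ O(M^{-1/4})&\text{if }M\ge A^8.\end{cases}\tag{10}$$

Call a sequence *slow* if it is $O(1)$ and, for some $x$ and all $M\ge A^8$, it oscillates by $O(M^{-1/4})$ on every $I$ on which $|x+k\Phi|_{\mathbb T}\ge M/q$.

*Step 3: a singular integral.* Let $f_1,f_2$ be slow, with $f_1$ supported in $0<j<q$. We claim that the matrix with entries
$$\kappa(j\Phi)f_1(j)f_2(k)\ \text{ at }(k+j,k+q-j),\qquad \kappa(y)=q^{-1}\cot\pi y,$$
has norm $O(\log A)$.

Fix a smooth $\omega$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\kappa_s(y)=\kappa(y)\big(1-\omega(q2^{-8s}|\sin\pi y|)\big)$, which vanishes once $2^{8s}\ge q$. Let $s_0$ be the least integer with $2^{s_0}\ge A^8$.

For $s\ge s_0$ with $2^{8s}<q$, cut the matrix into dyadic squares of side $\ell_s=2^{\lfloor\log_2q\rfloor}4^{-s}$. Write $F=f_1(j)f_2(k)$. Let $F_s$ be constant on each square and equal to one of the values of $F$ there, and put $F_{s_0-1}=0$. Then
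$$\kappa F=(\kappa-\kappa_{s_0})F+\sum_{s\ge s_0}(\kappa_s-\kappa_{s+1})(F-F_s)+\sum_{s\ge s_0}\kappa_s(F_s-F_{s-1}).\tag{11}$$

In a row or column of squares, $O(4^s)$ squares meet the support of $F$. By slowness with $M=2^s$, $F$ oscillates by $O(2^{-s/4})$ on all but $O(2^s)$ of them. So the oscillations along a row or column add up to $O(4^s2^{-s/4})$.

The first term of (11) has norm $O(\log A)$ by Schur's test. By (9) with $M=2^{8s}$, the sum of $|\kappa_s-\kappa_{s+1}|(j\Phi)$ over $\ell_s$ consecutive $j$ is $O(4^{-s})$. Schur's test then bounds the $s$-th term of the first sum by $O(2^{-s/4})$.

For the last sum it suffices to show that $\kappa_s(j\Phi)$, restricted to one square, has norm $O(4^{-s})$. The block Schur test then gives $O(1)$ for $s=s_0$ and $O(2^{-s/4})$ for $s>s_0$.

Splitting by parity leaves two Toeplitz matrices of size at most $\ell_s$. Since $\kappa_s$ is odd, and smooth on the scale $2^{8s}/q$,
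$$|\hat\kappa_s(m)|\le Cq^{-1}(1+|m|2^{8s}/q)^{-2}.$$
Group the frequencies into runs of $\lceil q2^{-8s}\rceil$ integers. By (7), the points $m\Phi$ in one run are separated by $c2^{4s}/(Aq)\ge c/\ell_s$. The large sieve inequality [17] says that exponentials with $d$-separated frequencies have, on $\ell$ consecutive integers, a Gram matrix of norm at most $\ell+1/d$. Each run therefore contributes at most $C\ell_s\max|\hat\kappa_s(m)|$. The total is $O(\ell_s/q)$, which proves the claim.

*Step 4: conclusion.* For $0<j<q$, and with a real $\beta$ and a sign independent of $j$,
$$B(q,j)=\pm e^{i\beta j}\sin(\pi\eta)\,(\cot\pi j\Phi+i)\,f_1(j),\qquad f_1(j)=\prod_{l=1}^{j-1}\frac{\sin\pi(l\Phi-\eta)}{\sin\pi l\Phi}.$$
By (10), $f_1$, extended by zero, is slow. Phases linear in $j$ and $k$ can be removed by diagonal unitaries, and the term $+i$ is handled by Schur's test. So for any slow $f_2$, the matrix $B(q,j)f_2(k)$, restricted to $0<j<q$, has norm $O(\hbar\log A)$.

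For $f_2=1$ this matrix is a convolution. The bound on its symbol shows that, for $N=q$, the terms $0<l<q$ of (6) add up to $O(\hbar\log A)$. In particular $\Pi_q=O(1)$. Since $\Pi_q(k)t_k=\Pi_q(k-1)t_{k+q}$, (10) shows that $f_2(k)=(-1)^{pk}\Pi_q(k)$ is slow. Hence the part $0<j<q$ of (4) also has norm $O(\hbar\log A)$. The remaining terms, with $j,l\in\{0,q\}$, form $H_q$. ∎

*Sine products.—* Let $\mathcal G$ be Catalan's constant, $\gamma=4\mathcal G/\pi$, and $\mathcal M=e^{\gamma\Sigma_n}$. For $q=q_n$ we attach to an energy $x$ the vector
$$\xi(x,\Phi)=(v,w),\qquad v=\mathcal M^{-1/2}\big(u_0(x),\dots,u_{q-1}(x)\big),\qquad w=\big(P_q(x),P_{q-1}(x)\big).$$
The Christoffel–Darboux formula reads
$$\det\big(w(x),w(y)\big)=(x-y)\,[q-1]!^{\,2}\,\mathcal M\,\langle v(x),v(y)\rangle .\tag{12}$$

**Proposition 3:** *Let $q=q_n$, and let $\Phi\in\mathbb C$ lie within $q^{-3}$ of $\alpha$ or of $p_n/q_n$. Then $q^{-C}\le|[q-1]!|\le q^C$, and each component of $\xi(H,\Phi)$ has coefficients $O(q^C)$ in the expansion (5). If $\Phi$ is real and $x\in S(\Phi)$, then $|\xi(x,\Phi)|\le q^C$, and for real $y$*
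$$|\xi(y,\Phi)-\xi(x,\Phi)|\le q^C\mathcal M|y-x|\quad\text{if}\quad |y-x|\le q^{-C}/\mathcal M .\tag{13}$$

**Proof:** First let $\Phi=\alpha$. Put $\eta_l=q_l\alpha-p_l$ and $\hbar_l=q_l|\eta_l|$, so that $1/\hbar_l=a_{l+1}+O(1)$. With $\mathrm{Cl}(x)=\sum_{j\ge1} j^{-2}\sin jx$, we claim that
$$\log|[N]!|=-\sum_{l<n}\frac{\mathrm{Cl}(2\pi N|\eta_l|)}{2\pi\hbar_l}+O(\log q)\qquad(0\le N<q).\tag{14}$$
Formulas of this kind are known for Sudler products [18]. We prove the version we need.

Let $L(x)=\log|2\sin\pi x|$ and $L_T(x)=-\sum_{k\ge1}\omega(4k/T)k^{-1}\cos2\pi kx$. Summation by parts gives $|L-L_T|\le C\log\big(1+(T|x|_{\mathbb T})^{-2}\big)$. Replacing $L$ by $L_q$ therefore changes $\sum_{m=1}^NL(m\alpha)$ by $O(1)$.

Write $L_q=\sum_{l<n}g_l$ with $g_l=L_{q_{l+1}}-L_{q_l}$, and abbreviate $a=a_{l+1}$. We have $|g_l|\le C\min\big(\log 2a,(q_l|x|_{\mathbb T})^{-2}\big)$. So the sum of $|g_l|$ over $q_l$ consecutive orbit points is $O(\log2a)$. At this cost we may average $\sum_{m=1}^Ng_l((m+m')\alpha)$ over $0\le m'<q_l$.

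The frequencies of $g_l$ satisfy $q_l/4<k<q_{l+1}/2$. After averaging, a frequency not divisible by $q_l$ contributes $O\big(k^{-1}q_l^{-1}|kp_l/q_l|_{\mathbb T}^{-2}\big)$, and these terms total $O(\log2a)$. The frequency $k=jq_l$ contributes
$$-\omega(4k/q_{l+1})\frac{\sin 2\pi jN|\eta_l|}{2\pi j^2\hbar_l}+O(1/j).$$
Removing the cutoff from the main terms costs $O(1)$. Since $\sum_{l<n}\log2a_{l+1}=O(\log q)$, (14) follows.

The function $\mathrm{Cl}$ is odd, with modulus of continuity $Ch\log(2+1/h)$. Also $(q-1)\eta_l\equiv q_l\eta_n-\eta_l=O(\hbar_l)$ modulo one. Thus (14) gives $\log|[j]![q-1-j]!|=O(\log q)$. This gives the required bounds on $[q-1]!$, on $B(q-1,j)$, and on $B(q,j)=B(q-1,j-1)[q]/[j]$.

Next,
$$4\,\mathrm{Cl}(x)+4\,\mathrm{Cl}(y)-2\,\mathrm{Cl}(x+y)\le8\mathcal G .$$
Indeed, where $x$, $y$ or $x+y$ vanishes modulo $2\pi$, the left side is at most $2\max\mathrm{Cl}<8\mathcal G$. Since $\mathrm{Cl}'(x)=-\log|2\sin(x/2)|$, its only other critical points are $x=y=\pm\pi/2$, and $\mathrm{Cl}(\pi/2)=\mathcal G$. By (14), $|B(N,j)|^4\le q^C\mathcal M\,|[N]!|^2$ for $N<q$. This bounds the coefficients of $v(H)$.

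These bounds are uniform among irrationals with the same first $n$ partial quotients, so they also hold at $p_n/q_n$. Moving $\Phi$ by $q^{-3}$ multiplies each $[m]$, $0<m<q$, by $1+O(1/q)$. This proves everything except (13).

The solution of the recurrence for $u$ with initial values $\tilde u_0=0$ and $\tilde u_1=1/[1]$ is
$$\tilde u_N=\sum_{0\le 2s<N}\frac{(-1)^s}{[N-s]}\,u_{N-1-2s}.\tag{15}$$
To check this, substitute and use $[m+s]+[m-s]=2[m]\cos\pi s\Phi$. With norms taken on $[0,q)$, (15) gives $\|\tilde u\|\le Cq^2\|u\|$. Variation of constants gives
$$\|u(y)-u(x)\|\le2|y-x|\,\|\tilde u(x)\|\,\|u(x)\|\,\|u(y)\|,$$
which proves (13) for $v$.

For $N=q-1,q$, expand
$$\frac{P_N(x)-P_N(y)}{x-y}=\sum_{m,m'<q}d_{mm'}u_m(x)u_{m'}(y).$$
The matrix $J_0$ splits into two half-lines, and $\partial_\theta J_\theta$ joins them by the single bond $\partial_\theta t_0=2\pi$. Hence $\pm2\pi d_{mm'}$ is the entry of $\partial_\theta P_N(J_\theta)|_{\theta=0}$ at $(m,-1-m')$. It is $O(q^C)$ by (5). This proves (13) for $w$. ∎

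*Gap edges.—* We now show that the bound $K_{q_n}\le q_n^C\mathcal M$ is nearly attained at a gap edge. We use the notation of Proposition 2.

**Proposition 4:** *Let $p/q$ and $\Phi$ lie in $\mathcal I$, with $q$ large and $\epsilon$ small. There is a sign $\sigma$, independent of $\Phi$, such that $P=\sigma P_q$ satisfies*
$$z:=P(E)=4+O(\epsilon).$$
*Let $r>0$ be the least number with $P(E+r)=10$. Then $r\le C/q$, and $0<P'\le C/r$ on $[E-cr,E]$.*

**Proof:** Assume for now that

$(*)$ $P$ has no zero in the gap, and $P\ge2$ at its finite ends.

By (8), $|P|\le5$ on $S$. The zeros $\lambda$ of $P$ are eigenvalues of a truncation of $J_0$, so they lie in $[-4,4]$. In a bounded gap $(\log P)''\le-q/64$, and in the unbounded gap $(\log P)'\ge q/9$ on $[E,E+1]$. In both cases $r\le C/q$.

The zeros beyond the gap change $\log P$ by $O(qr)=O(1)$ between $E$ and $E+r$. Hence $\sum_{\lambda<E}\log\big(1+r/(E-\lambda)\big)\le C$, and so $\sum_{\lambda<E}1/(E-\lambda)\le C/r$. Together with the concavity of $\log P$, this gives the assertion about $P'$.

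The polynomial
$$\Gamma(x)=\frac{(E-x)(10-P(x))}{E+r-x}$$
has degree $q$, vanishes at $E$, and is $O(1)$ on $S$. Moreover $|\Gamma|\ge c$ on $S\setminus[E-cr,E]$. Therefore $z-P(H)+C\,\Gamma(H)^2\ge0$.

Let $\phi$ be a state with $\phi((H-E)^2)=0$. Write $\sigma U^q=c_1+is_1$ and $\sigma V^q=c_2+is_2$ with self-adjoint $c_j,s_j$. For $\eta\ne0$ put $\mathsf a=s_1-i\,\mathrm{sgn}(\eta)s_2$. Then
$$0\le\phi\big(\mathsf a^*(z-P+C\Gamma^2)\mathsf a\big)\le\mathrm{Re}\,\phi\big(\mathsf a^*[\mathsf a,P(H)]\big)+C\|[\mathsf a,\Gamma(H)]\|^2 .$$

Conjugation by $U^q$ or $V^q$ multiplies the other generator by $e^{\pm2\pi i\eta}$. By Bernstein's inequality, $\|[\mathsf a,Y]\|\le C\hbar\|Y\|$ whenever $Y$ has degree at most $q$. So, with an error $O(\hbar\epsilon)$, we may drop the last term and replace $P(H)$ by $\sigma H_q=2(c_1+c_2)$. The relation $U^qV^q=e^{2\pi iq\eta}V^qU^q$ gives
$$\mathrm{Re}\;\mathsf a^*[\mathsf a,\sigma H_q]=-4\pi\hbar\,(1-c_1c_2)(c_1+c_2)+O(\hbar^2).$$
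On the state $\phi$, $c_1+c_2$ acts as $z/2+O(\epsilon)$. Also $\mathrm{Re}\,c_1c_2\le(c_1+c_2)^2/4$. We obtain $z(1-z^2/16)\le C\epsilon$. Since $2\le z\le4+\epsilon$, it follows that $z=4+O(\epsilon)$. The same argument applies at the other end of the gap.

At $p/q$, Chambers' relation gives $(*)$ for one sign $\sigma$, with value $4$ at the ends. We have just shown that $(*)$ forces these values to exceed $3$. As $\Phi$ moves away from $p/q$, the zeros stay real and cannot cross the ends. So $(*)$ persists by continuity. ∎

Split $\mathbb Z$ into blocks $[bq,(b+1)q)$, and write $\psi_b\in\mathbb C^q$ for the restriction of a sequence $\psi$ to block $b$. At $\theta=0$, the matrix $H_q$ joins only the sites $k$ and $k+q$. Since $p(q+1)-q$ is odd, (6) shows that this real entry has modulus
$$2\big|\sin\pi\eta\big(k+\tfrac{q+1}2\big)\big|=2|\sin\pi\hbar b|+O(\hbar)\qquad(k\text{ in block }b).\tag{16}$$

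**Proposition 5:** *Suppose $\hbar>0$, $|P_q(x)|\ge4-C\epsilon$ and $Q\ge q/(2\hbar)$. Then*
$$K_Q(x)\ge K_q(x)\,e^{(\gamma-o(1))/\hbar}\qquad\text{as }\epsilon\to0.\tag{17}$$
*If (2) holds, then at flux $\alpha$*
$$K_{q_n}(E)\ge e^{(\gamma-o(1))\Sigma_n}\qquad\text{as }n\to\infty.\tag{18}$$

**Proof:** Let $N_b$ be the norm of $u(x)$ on block $b$, so $N_{-1}=0$. From $P_q(J_0)u=P_q(x)u$, (8) and (16),
$$N_{b+1}+N_{b-1}\ge\tau_bN_b,\qquad \tau_b=\frac{4-C\epsilon}{2\sin\pi\hbar b+C\epsilon}.$$
As $b$ increases from zero, $\tau_b$ decreases. It reaches $2$ when $\frac12-\hbar b$ is of order $\sqrt\epsilon$. Until then write $\tau_b=\lambda_b+1/\lambda_b$ with $\lambda_b\ge1$. Since $\lambda_b$ decreases, induction gives $N_{b+1}\ge\lambda_bN_b$. Now (17) follows from
$$\hbar\sum_b\log\lambda_b\longrightarrow\int_0^{1/2}\log\cot\frac{\pi s}2\,ds=\frac\gamma2 .$$

For $q_j\le m<q_{j+1}$ and $j<l$ we have $|mp_l/q_l|_{\mathbb T}\ge1/(2q_{j+1})$. So (7) holds for $p_l/q_l$ with
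$$A_l=2+C\sum_{j<l}2^{-(l-j)/4}\sqrt{a_{j+1}}.$$
Condition (2) implies $n=o(\Sigma_n)$, and hence $\sum_{l<n}A_l\le C\sqrt{n\Sigma_n}=o(\Sigma_n)$.

Fix a small $\epsilon_0$. The indices $l<n$ with $C_0\hbar_l\log A_l>\epsilon_0$ satisfy $a_{l+1}\le C_0\epsilon_0^{-1}\log A_l$, so they contribute $o(\Sigma_n)$ to $\Sigma_n$. At every other large $l$, Proposition 4 lets us apply (17) with $x=E$, $q=q_l$ and $Q=q_{l+1}$. Multiply these inequalities, using that $K_N$ increases with $N$, and let $\epsilon_0\to0$. ∎

*The lowest Landau level.—* A partial quotient much larger than the sum of its predecessors needs a separate argument. We must exclude two nearly degenerate Landau levels at the edge.

**Proposition 6:** *There is a constant $C_1$ with the following property. Let $a=a_{n+1}\ge C_1\Sigma_n$ and $Q=q_{n+1}$, and let $\Phi$ be real with $|\Phi-\alpha|\le Q^{-3}$. If $x\in S(\Phi)$ and $|x-E|\le Q^{-C_1}/\mathcal M$, then $|x-E|\le e^{-ca}$.*

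**Proof:** Take $q=q_n$ and $A=q$. Then $q/\hbar=Q+O(q)$, and $\epsilon=C_0\hbar\log q$ is small when $C_1$ is large. Put $\epsilon_1=Q^{-C_2}$. We choose $C_2$ large first, and then $C_1$.

By (13), $r\ge q^{-C}/\mathcal M$, so $0\le E-x\le\epsilon_1r$. By Proposition 4, (17) applies to both $x$ and $E$. Let $\psi^x,\psi^E$ be the normalized restrictions of $u(x),u(E)$ to $[0,Q)$. Their boundary errors are controlled by (17) and by Proposition 3 at index $n+1$:
$$\|(J_0-x)\psi^x\|+\|(J_0-E)\psi^E\|\le e^{-ca}\le\epsilon_1r .$$
If $|\langle\psi^x,\psi^E\rangle|>\frac12$, the conclusion follows from the symmetry of $J_0$. Suppose, for a contradiction, that it is at most $\frac12$.

Put $R=r(E+r-J_0)^{-1}$, so $\|R\|\le1$. Every unit vector $\psi$ in the real plane spanned by $\psi^x,\psi^E$ satisfies $\|(1-R)\psi\|\le C\epsilon_1$. We cut one of these vectors in two, as in the Wronskian proof that one-dimensional eigenvalues are simple.

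Let $b_*=\lfloor1/(2\hbar)\rfloor$, and let $\chi$ project on the blocks $b<b_*$. The commutator $[R,\chi]=R[J_0,\chi]R/r$ is real, antisymmetric and of rank at most two. Write it as $s(e_1e_2^T-e_2e_1^T)$, with $e_1,e_2$ orthonormal and $0\le s\le2$. Its matrix elements in our plane are $O(\epsilon_1)$. So the map $\psi\mapsto(\langle e_1,\psi\rangle,\langle e_2,\psi\rangle)$ on this plane satisfies $s|\det|\le C\epsilon_1$. Its least singular vector $\psi$ then has $\|[R,\chi]\psi\|\le C\sqrt{\epsilon_1}$.

By Proposition 4, $|P(y)-z|\le C|1-r/(E+r-y)|$ on $S$. Hence both $\varphi=\chi\psi$ and $\varphi=(1-\chi)\psi$ satisfy
$$\|(P(J_0)-z)\varphi\|\le C\sqrt{\epsilon_1}.\tag{19}$$

Conjugate by a diagonal matrix of signs so that the entries of $\sigma H_q$ are nonnegative. By (8), (16) and (19),
$$4-C\epsilon\le\sum_b4|\sin\pi\hbar b|\,\|\psi_b\|^2 .$$
Only blocks $0\le b\le1/\hbar+O(1)$ occur. So at least half the mass of $\psi$ lies in the window $|b-b_*|\le C\sqrt\epsilon/\hbar$.

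In this window the entries (16) are $2+O(\epsilon)$, and (19) gives
$$\|\varphi_{b+1}-2\varphi_b+\varphi_{b-1}\|\le C\epsilon\big(\|\varphi_{b-1}\|+\|\varphi_b\|+\|\varphi_{b+1}\|\big)+C\sqrt{\epsilon_1}.$$
Thus the quantity $\|\varphi_b\|+\epsilon^{-1/2}\|\varphi_{b+1}-\varphi_b\|$ grows in one step, in either direction, by at most a factor $1+C\sqrt\epsilon$ and a summand $C\sqrt{\epsilon_1/\epsilon}$. It vanishes on one side of $b_*$. The total amplification across the window is $e^{C\epsilon/\hbar}\le q^C$. Both halves of $\psi$ therefore have norm at most $Q^C\sqrt{\epsilon_1}$ in the window. For large $C_2$ this is a contradiction. ∎

*Smoothness.—* We now prove that (2) is sufficient. As in KAM theory [19], smoothness will come from holomorphic approximations on shrinking discs.

**Proposition 7:** *Assume (2). There are radii $\rho_n=e^{-o(\Sigma_n)}$ and holomorphic functions $E_n$ on $|\Phi-\alpha|<\rho_n$, with $|E_n|\le C$, such that for real $\Phi$ in this disc*
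$$|E(\Phi)-E_n(\Phi)|\le e^{-c\Sigma_{n+1}} .$$

**Proof:** Put $q=q_n$ and $\xi_\Phi=\xi(E(\Phi),\Phi)$. Let $v_0$ be the smaller of $1$ and the norm of the $v$ component of $\xi_\alpha$. Put $Z=q_{n+1}/v_0$. By (2) and (18), $Z=e^{o(\Sigma_n)}$.

*Step 1: the set $\xi(S(\Phi),\Phi)$ moves slowly.* We use the cutoff argument of [9]. For a real vector $\xi^*$ with $|\xi^*|\le q^C$, let
$$\mathcal D(x,\Phi)=\sum_j\big(\xi_j(x,\Phi)-\xi_j^*\big)^2 .$$
The matrix $\mathcal D(J_\theta,\Phi)$ has bandwidth $2q$. By Proposition 3, its entries at sites $|k|\le\Lambda$ are holomorphic and $O(q^C)$ for $|\Phi-\alpha|\le q^{-3}/\Lambda$.

For real $\Phi$, $\min_{S(\Phi)}\mathcal D$ is the infimum of $\langle\psi,\mathcal D(J_\theta,\Phi)\psi\rangle$ over $\theta$ and unit vectors $\psi$. Cut $\psi$ into pieces of length $\Lambda$, average over the position of the cuts, and shift $\theta$. This shows that requiring $\psi$ to be supported in $[0,\Lambda]$ raises the infimum by at most $q^C/\Lambda$. For such $\psi$, Cauchy's estimate bounds the change between $\alpha$ and $\Phi$ by $q^C\Lambda|\Phi-\alpha|$.

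Take $\Lambda=\lceil|\Phi-\alpha|^{-1/2}\rceil$. We find that for $|\Phi-\alpha|\le q^{-7}$, the sets $\xi(S(\Phi),\Phi)$ and $\xi(S(\alpha),\alpha)$ are within Hausdorff distance
$$h=q^C|\Phi-\alpha|^{1/4}.$$

*Step 2: following the edge.* Let $|\Phi-\alpha|\le Z^{-C}$ with $C$ large. Suppose that the vectors $\xi$ of two points $x,y\in S(\Phi)$ are within $v_0/4$ of $\xi_\alpha$. Then $\langle v(x),v(y)\rangle\ge v_0^2/4$. By (12), $x-y$ has the sign of $\det(w(x),w(y))$, and
$$|x-y|\le Z^C\mathcal M^{-1}\big|\det\big(w(x),w(y)\big)\big| .\tag{20}$$
This is smaller than the length of the gap. So if $y=E(\Phi)$, then $x\le y$ and the determinant is nonpositive.

Assume that $|\xi_\Phi-\xi_\alpha|\le v_0/8$. By Step 1, choose $x\in S(\Phi)$ with $|\xi(x,\Phi)-\xi_\alpha|\le h$, and $x'\in S(\alpha)$ with $|\xi(x',\alpha)-\xi_\Phi|\le h$. The determinants for the pairs $(x,E(\Phi))$ and $(x',E(\alpha))$ are both nonpositive. By antisymmetry their sum is $O(q^Ch)$, so each of them is $O(q^Ch)$. Now (20) and (13) give
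$$|\xi_\Phi-\xi_\alpha|\le Z^Ch .\tag{21}$$
This is less than $v_0/16$. Since $\xi_\Phi$ is continuous in $\Phi$, (21) holds on the whole interval.

Let $\zeta=Z^{-C_3}$ with $C_3$ large. Shrink the interval, keeping a radius of the form $Z^{-C}$, so that (21) is at most $\zeta$. If $x\in S(\Phi)$ and $|\xi(x,\Phi)-\xi_\alpha|\le\zeta$, then (20) gives $|x-E(\Phi)|\le q_{n+1}^{-C_1}/\mathcal M$. Consequently
$$|x-E(\Phi)|\le e^{-c\Sigma_{n+1}}.\tag{22}$$
This is immediate if $a_{n+1}<C_1\Sigma_n$, and follows from Proposition 6 otherwise.

*Step 3: the approximant.* Take $\xi^*=\xi_\alpha$, and let $\mathcal D_0=q^C$ bound $\mathcal D$ on the spectra. Put $N=\lceil\mathcal D_0Z/\zeta^2\rceil$. By Step 1 there are $\theta$ and a unit vector $\psi$, supported in $[0,Z^C]$, with $\langle\psi,\mathcal D(J_\theta,\alpha)\psi\rangle\le\mathcal D_0/(2N)$. Define
$$E_n(\Phi)=\frac{\langle\psi,J_\theta\,\Xi\,\psi\rangle}{\langle\psi,\Xi\,\psi\rangle},\qquad \Xi=\big(1-\mathcal D(J_\theta,\Phi)/\mathcal D_0\big)^N .$$
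At $\alpha$ the denominator is at least $\frac12$.

Only sites $|k|\le Z^C$ enter this expression. On a complex disc of radius $\rho_n=Z^{-C_4}$, with $C_4$ large, the restriction of $\mathcal D/\mathcal D_0$ to these sites changes in norm by at most $1/(10N)$. There the denominator has modulus at least $\frac14$ and the numerator is bounded.

For real $\Phi$, $E_n(\Phi)$ is the mean of a probability measure on $S(\Phi)$. This measure gives mass at most $4e^{-Z}$ to the set $\mathcal D>\zeta^2$, and (22) holds on the complement. Since $Z\ge q_{n+1}\ge\Sigma_{n+1}$, the proposition follows. ∎

To deduce smoothness, we may assume that $\rho_n$ decreases to zero. The difference $E_n-E_{n-1}$ is bounded on the disc of radius $\rho_n$, and is $O(e^{-c\Sigma_n})$ on its real diameter. By the two-constants theorem it is $O(e^{-c\Sigma_n})$, with a smaller $c$, on the disc of radius $\rho_n/2$. Since $\rho_n=e^{-o(\Sigma_n)}$, the same kind of bound holds for each fixed derivative on the disc of radius $\rho_n/4$.

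Summing over $n$ has two consequences. The $k$-th derivative of $E_n$ is bounded on $|\Phi-\alpha|\le\rho_n/4$, uniformly in $n$. Also, the Taylor polynomials of $E_n$ at $\alpha$ of degree $k-1$ converge to a polynomial $T_k$, with error $O(e^{-c\Sigma_{n+1}})$. For real $\Phi$ with $\rho_{n+1}\le4|\Phi-\alpha|\le\rho_n$, we obtain
$$|E(\Phi)-T_k(\Phi)|=O\big(|\Phi-\alpha|^k+e^{-c\Sigma_{n+1}}\big)=O(|\Phi-\alpha|^k).$$
So $E$ is smooth at $\alpha$.

*Corners.—* To show that (2) is necessary, we need a version of the corner formula of [6–8] with a uniform remainder. Let $p/q=p_n/q_n$, and now put $Z=e^{\Sigma_n}$ and $z(\Phi)=\sigma P_q(E(\Phi),\Phi)$.

**Proposition 8:** *For $0<\delta\le Z^{-C}$,*
$$z(p/q+\delta)+z(p/q-\delta)-2z(p/q)\le-\delta .\tag{23}$$

**Proof:** Here $\hbar=q^2\delta$, and we take $A=q$. Let $\phi_\pm$ be states at flux $p/q\pm\delta$ with $\phi_\pm((H-E)^2)=0$. By Propositions 2 and 4,
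$$\phi_\pm\big(|\sigma U^q-1|^2+|\sigma V^q-1|^2\big)=\phi_\pm(4-\sigma H_q)\le C\epsilon .\tag{24}$$
By the Cauchy–Schwarz inequality, the left side is at least
$$|\phi_\pm([U^q,V^q])|=|1-e^{2\pi i\hbar}|\,|\phi_\pm(V^qU^q)|\ge\hbar .$$
Hence $\phi_\pm(\sigma H_q)\le4-q^2\delta$.

We next show that $\phi_+$ and $\phi_-$ nearly agree. Let $\mathsf u,\mathsf v,\mathsf h$ be the $q\times q$ matrices that represent $U,V,H$ at flux $p/q$, with $\mathsf u^q=\mathsf v^q=\sigma$. The eigenvalues of $\mathsf h$ are the roots of $\sigma P_q=4$. By Proposition 4 and (13), $E_*=E(p/q)$ is a simple eigenvalue, at distance at least $cr\ge Z^{-C}$ from the others.

Define matrices $\varrho_\pm$ by
$$\mathrm{tr}(\varrho_\pm\mathsf u^\mu\mathsf v^\nu)=\phi_\pm(U^\mu V^\nu),\qquad0\le\mu,\nu<q .$$
By (24), this relation holds for all $|\mu|,|\nu|\le q$ with error $O(q^C\sqrt\delta)$. The states $\phi_\pm$ vanish on $(H-E)U^\mu V^\nu$ and on $U^\mu V^\nu(H-E)$, and $E=E_*+O(\sqrt\delta)$ by fact 1. The monomials form an orthogonal basis of the matrix algebra, so
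$$\|(\mathsf h-E_*)\varrho_\pm\|+\|\varrho_\pm(\mathsf h-E_*)\|\le q^C\sqrt\delta .$$
Since $\mathrm{tr}\,\varrho_\pm=1$, both matrices are within $Z^C\sqrt\delta$ of the eigenprojection for $E_*$. Therefore $\phi_+(U^\mu V^\nu)-\phi_-(U^\mu V^\nu)=O(Z^C\sqrt\delta)$ for $|\mu|,|\nu|\le q$.

The coefficients of $P_q(H)-H_q$ vanish at $p/q$. By Proposition 3 they are $O(q^C)$ on a disc of radius $q^{-3}$. At $p/q\pm\delta$ they are thus $O(q^C\delta)$, and opposite up to $O(q^C\delta^2)$. The two expectations of $P_q(H)-H_q$ therefore add up to $O(Z^C\delta^{3/2})$. Since $z(p/q)=4$, the left side of (23) is at most $-2q^2\delta+Z^C\delta^{3/2}$. ∎

At the point $(E_*,p/q)$, Proposition 3 and (15) bound all transfer matrices of $J_0$ between sites of $[0,q)$ by $Z^C$. By variation of constants, $|P_q(x,\Phi)|\le Z^C$ on a complex polydisc of radius $Z^{-C}$ around this point. Its first and second derivatives obey the same kind of bound on the polydisc of half the radius.

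Suppose now that (2) fails, so that $Z\le q_{n+1}^{\Lambda}$ for some $\Lambda$ and infinitely many $n$. Suppose also that $E=T_k+O(|\Phi-\alpha|^k)$, with $k$ large compared with $1+\Lambda$. Take $\delta=q_{n+1}^{-k/2}$. The three fluxes in (23) lie within $2/q_{n+1}$ of $\alpha$, so $E=T_k+O(\delta^2)$ at each of them. There
$$z(\Phi)=\sigma P_q(T_k(\Phi),\Phi)+O(Z^C\delta^2),$$
and the first term on the right has second derivative $O(Z^C)$. The left side of (23) is therefore $O(Z^C\delta^2)=o(\delta)$ along these $n$. This contradicts Proposition 8 and completes the proof of the theorem.
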